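\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,parskip,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Bin}{\mathsf{Bin}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\dd}{\mathrm{d}}
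\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title{Private Black-Box Estimation with Nearly-Linear Dimension Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Private algorithms whose error adapts to the data, such as those for the geometric median \cite{HSU24,KLTY25}, have mostly been designed one estimator at a time. We give a single reduction that applies to every estimator with values in $\R^d$ and every convex notion of accuracy. Suppose an estimator, given $m$ samples, lands in an unknown convex set with probability $1-\exp(-\tO(d))$. Using it only as a black box, we obtain an $(\eps,\delta)$-differentially private estimator that lands in the same set from $O(\frac m\eps)+\tO(\frac d\eps)$ samples, up to a tolerance that enters the bounds logarithmically. The reduction is not told the location or shape of the set. We show that both the exponent $d$ and the factor $\frac1\eps$ are optimal up to logarithms. Methods based on depth and Helly's theorem lose a further factor of $d$. Our algorithm selects a subset of the data with a bias toward small volume, and then samples from a Gaussian fitted to a convex hull. The analysis uses the known bound on the Kannan--Lov\'asz--Simonovits constant to turn stability of volume into differential privacy. The result is statistical: the algorithm takes exponential time.
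\end{abstract}

\section{Introduction}\label{sec:intro}

In \emph{black-box estimation}, we are handed an estimator $f$ that maps datasets to points of $\R^d$. We may run $f$, but we cannot analyze it. The goal is to release an estimate about as accurate as that of $f$, subject to $(\eps,\delta)$-differential privacy (DP, Definition~\ref{def:dp}). The problem goes back to the sample-and-aggregate framework of \cite{NRS07}. In many applications, being accurate means landing in a convex set such as
\begin{equation}\label{eq:sets}
\calC=\{\theta : F_P(\theta)\le \min F_P+\alpha\}\qquad\text{or}\qquad \calC=\{\theta:\norm{\theta-\theta_P}_P\le\alpha\},
\end{equation}
where $F_P$ is a convex risk and $\norm{\cdot}_P$ is a norm, e.g., a Mahalanobis norm. Both depend on the unknown data distribution $P$, so the algorithm knows neither where $\calC$ is nor what it looks like.

Noise calibrated to the worst dataset is useless here, since $f$ may have unbounded sensitivity. The private geometric median algorithms of \cite{HSU24,KLTY25} show what one can hope for instead. They are private on all inputs, yet their error is governed by the radius of a ball that contains most of the points. Kumar, Liu, Tian, and Yang \cite{KLTY25} place this result within a wider program, which is to combine worst-case privacy with the accuracy available on typical data. Their analysis is tailored to one objective and to the Euclidean norm. We ask what this program can achieve for an arbitrary estimator in an unknown geometry.

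The following object plays the role of the effective radius. Split the data into $N$ blocks, $\calD=(x_1,\ldots,x_N)$, and let $\calD_T$ denote the blocks indexed by $T\subseteq[N]$. For $t\in[N]$, define the \emph{effective hull}
\begin{equation}\label{eq:hull}
\calH_t(\calD):=\conv\{f(\calD_T): T\subseteq[N],\ |T|=t\}.
\end{equation}
Under every convex loss at once, a point of $\calH_t(\calD)$ is at least as good as the worst of these evaluations. It therefore suffices to find such a point privately. We want $\frac tN$ to be large, so that each evaluation sees much of the data. We also want $N$ to be small, so that few evaluations have to succeed. Sample-and-aggregate is the case $t=1$.

For $d=1$, black-box estimation is well understood \cite{LRSS25,SS25}. In higher dimensions the known tools are based on depth \cite{BMNS19,NTY25,AAS26}, and they meet the following obstacle. Call a point $s$-deep if it stays in the hull after any $s$ blocks are removed. To find a deep point in $\R^d$, the exponential mechanism needs $s\gtrsim\frac d\eps$.\footnote{In the abstract and in Section~\ref{sec:intro}, $\tO$ and $\gtrsim$ hide polylogarithmic factors in $d$, $\frac1\eps$, $\frac1\delta$, and the ratio $\frac\rho r$ of a diameter to a tolerance.} Helly's theorem guarantees such a point only when $N\ge t+(d+1)s$. This route therefore needs $N\gtrsim \frac{d^2}{\eps}$ blocks. With $t\approx \eps N$, it asks $f$ to succeed with probability about $1-e^{-d^2}$. For a typical $d$-parameter model, that level of confidence multiplies the sample complexity by $d$. By contrast, confidence $1-e^{-d}$ is usually free.

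\subsection{Our results}\label{ssec:results}

We show that confidence $1-\exp(-\tO(d))$ is enough.

\begin{theorem}[informal, see Theorem~\ref{thm:stat}]\label{thm:intro_stat}
Let $f$ be any estimator that takes $m$ samples, and let $\rho,r>0$. There is an $(\eps,\delta)$-DP algorithm, using $f$ as a black box and taking $O(\frac m\eps)+\tO(\frac d\eps)$ samples, with the following guarantee. For every distribution $P$ and every convex $\calC\subset\R^d$ of diameter at most $\rho$, if $f$ lands in $\calC$ with probability $1-\exp(-\tO(d))$, then the algorithm lands within distance $r$ of $\calC$ with probability $1-\delta$.
\end{theorem}

Many estimators have sample complexity of the form $(d+\log\frac1\beta)\cdot g(\alpha)$ at error $\alpha$ and failure probability $\beta$. For each of them, under each convex loss, Theorem~\ref{thm:intro_stat} says that privacy costs a factor of $\tO(\frac1\eps)$. Individual losses need not be Lipschitz or bounded, and no bound on the location of $\calC$ is needed. Privacy holds even when a whole block of samples is changed. Hence the same bound holds under user-level DP, given $\tO(\frac d\eps)$ users with equally many samples.

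Theorem~\ref{thm:intro_stat} follows from a guarantee that holds on every dataset.

\begin{theorem}[informal, see Theorem~\ref{thm:hull}]\label{thm:intro_hull}
For any $f$ and $r>0$, there is an $(\eps,\delta)$-DP algorithm that, with probability $1-\delta$, returns a point within distance $r$ of $\calH_t(\calD)$, provided that $\calH_t(\calD)$ has diameter at most $\rho$ and $N\ge \frac{40t}{\eps}+\tO(\frac d\eps)$.
\end{theorem}

Varying $t$ gives a tradeoff. If $f$ fails with probability $e^{-\Gamma}$, for $\Gamma$ between polylogarithmic and $d$, then privacy multiplies the number of samples by $\tO(\frac{d}{\Gamma\eps})$. Theorem~\ref{thm:lower} shows that a factor of $\Omega(\frac d{\Gamma\eps})$ is necessary, so the whole tradeoff is optimal up to logarithms. Without convexity, the cost can be exponential in $d$ (Remark~\ref{rem:nonconvex}).

The generality has a price. Our algorithm makes $\binom Nt$ calls to $f$ and runs in time exponential in $N$. It is optimal among general reductions, but particular problems can do better. For example, it does not recover the $\sqrt d$ sample complexity of the Euclidean geometric median. Also, for small $\eps$ each evaluation sees only an $\Omega(\eps)$ fraction of the data. We can evaluate $f$ on all but $\tO(d)$ records if the privacy parameter is logarithmic in $N$ (Remark~\ref{rem:few}). We do not know whether this is possible at constant $\eps$.

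\subsection{Our techniques}

For $S\subseteq[N]$, let $V(S)$ be the hull of the evaluations that use only blocks in $S$, enlarged by a ball of radius $r$. The only property of $f$ that we use is that $V(S)$ grows with $S$. Instead of searching for a deep point, we search for a subset $S$ whose \emph{body} $V(S)$ is stable.

\paragraph{Volume peeling.} The logarithm of $\vol V(S)$ is monotone and ranges over an interval of length $\tO(d)$. So after discarding $\tO(d)$ influential blocks, no remaining block changes the volume by more than a $\frac1{\mathrm{polylog}}$ fraction. Discarding them greedily would itself leak information. We instead draw $S$ with probability proportional to $\lambda^{|S|}\vol(V(S))^{-K}$, where $\lambda\approx\eps$ and $K$ is polylogarithmic. Monotonicity makes the choice of $S$ among the other blocks insensitive to any one block. The penalty makes it very unlikely that $S$ contains a block with a large effect on the volume. Helly's theorem is never used.

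\paragraph{From volume to privacy.} If $V'\subseteq V$ have nearly equal volumes, their uniform distributions are close in total variation. This is far weaker than DP, because a uniform sample from $V$ falls outside $V'$ with probability much larger than $\delta$. We therefore sample from a Gaussian with the same mean as the uniform distribution and a scaled copy of its covariance. Two Gaussians are indistinguishable when their means are close and their covariances are close in relative \emph{Frobenius} norm. Closeness in each direction would lose a factor of $\sqrt d$ here. We avoid this loss by applying Klartag's bound on the Kannan--Lov\'asz--Simonovits (KLS) constant \cite{Kla23} to quadratic forms.

\paragraph{Staying inside the body.} The Gaussian sample must also lie in $V(S)$. The inscribed ellipsoid certifies this only after shrinking the Gaussian by $\sqrt d$, which would make the mean far too sensitive. A theorem of Bizeul and Klartag \cite{BK25} shows that a logarithmic factor suffices, even for bodies that are not symmetric. We include a short proof.

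\subsection{Related work}\label{ssec:related}

\paragraph{Black-box privacy.} Sample-and-aggregate \cite{NRS07} evaluates $f$ on disjoint blocks and combines the results with a private aggregator, such as FriendlyCore \cite{TCK22}. For real-valued $f$, overlapping subsets give much better accuracy \cite{CD20,LRSS25,SS25}. The work closest to ours is that of Afzali, Ashtiani, and Smith \cite{AAS26}, who evaluate vector-valued functions through a generalization of Tukey depth. Their framework includes private center points as a special case. For that problem, and for finding a point in a convex hull, the published sample bounds we know of are superlinear in $d$ \cite{BMNS19,KMMST25,NTY25}. Some of them depend much more mildly on the precision than ours does. Reductions from robustness to privacy \cite{HKMN23,AUZ23} have overhead nearly linear in $d$, but they start from a robust estimator and measure error in a metric known to the algorithm.

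\paragraph{Noise adapted to the data.} Gaussian noise shaped by a stable, unreleased covariance is the basis of covariance-aware mean estimation \cite{BGSUZ21,BHS23}, and we borrow this idea. Those algorithms need well-behaved data for their accuracy, and use the explicit form of the empirical covariance. Bounding the number of removed outliers by a volume potential goes back to \cite{DV04}. In private learning, Moran and Yan \cite{MY26} obtain nearly-linear bounds using a notion of rank, to which our log-volume is loosely analogous. To our knowledge, the volume-weighted selection in Section~\ref{sec:peel}, and its combination with the KLS bound, are new.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation and probability basics}

We write $\norm\cdot$ for the Euclidean norm, $\norm\cdot_{\op}$ and $\norm\cdot_\F$ for the operator and Frobenius norms, and $\ball(r)$ for the Euclidean ball of radius $r$ around the origin. Logarithms are natural. A \emph{convex body} is a compact convex set with nonempty interior. For a convex body $V$, we let $\mu_V$ and $\Sigma_V$ be the mean and covariance of the uniform distribution on $V$. We call $V$ \emph{isotropic} if $\mu_V=0$ and $\Sigma_V=I$. The \emph{gauge} of an isotropic body is $\norm x_V:=\inf\{s>0:x\in sV\}$. It is convex and subadditive, but need not be even.

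\begin{fact}[see \cite{BLM13}]\label{fact:prob}
Let $G\sim\Nor(0,I)$ and $s\ge1$.
\begin{enumerate}
\item If $g$ is $1$-Lipschitz, then $\Pr[g(G)>\E g(G)+\sqrt{2s}]\le e^{-s}$.
\item If $B$ is symmetric, then $\Pr[G^\top BG-\tr B>4s\norm B_\F]\le e^{-s}$.
\item If $X$ is binomial with mean $\nu$, then $\Pr[X\le\frac\nu2]\le e^{-\nu/8}$ and $\Pr[X\ge2\nu]\le e^{-\nu/3}$.
\end{enumerate}
\end{fact}

\subsection{Differential privacy}

Two datasets in $\calX^N$ are \emph{neighboring} if they differ in one entry. The set $\calX$ is arbitrary, so an entry may be a block of many samples.

\begin{definition}[Differential privacy]\label{def:dp}
An algorithm $\mathcal A$ is \emph{$(\eps,\delta)$-DP} if $\Pr[\mathcal A(\calD)\in\calE]\le e^\eps\Pr[\mathcal A(\calD')\in\calE]+\delta$ for all neighboring $\calD,\calD'$ and all events $\calE$.
\end{definition}

Iterating the definition gives \emph{group privacy}: if $\calD,\calD'$ differ in $h$ entries, then
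\begin{equation}\label{eq:group}
\Pr[\mathcal A(\calD)\in\calE]\le e^{\eps h}\left(\Pr[\mathcal A(\calD')\in\calE]+h\delta\right).
\end{equation}

\subsection{Log-concave measures}

\begin{fact}[\cite{KLS95}]\label{fact:inradius}
An isotropic convex body $V$ contains $\ball(1)$. In particular, $\norm\cdot_V$ is $1$-Lipschitz.
\end{fact}

\begin{fact}[\cite{Kla23}]\label{fact:kls}
There is a universal constant $C_0\ge2$ such that the following holds with $\psi^2:=C_0\log(2d)$. If $Y\in\R^d$ is log-concave with covariance $A$, then $\Var g(Y)\le\psi^2\norm A_{\op}\,\E\norm{\nabla g(Y)}^2$ for all smooth $g$.
\end{fact}

We use Fact~\ref{fact:kls} only for quadratic forms. If $\E Y=0$ and $M$ is symmetric, then $\E\norm{2MY}^2\le4\norm A_{\op}\norm M_\F^2$, so
\begin{equation}\label{eq:quad}
\Var(Y^\top MY)\le4\psi^2\norm A_{\op}^2\norm M_\F^2 .
\end{equation}

\begin{fact}[Stochastic localization, \cite{Eld13,LV17}]\label{fact:sl}
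Let $V$ be a convex body. There are a Brownian motion $(W_s)_{s\ge0}$ in $\R^d$ and adapted log-concave probability measures $(\pi_s)_{s\ge0}$ on $V$, with $\pi_0$ uniform, whose means $a_s$ and covariances $A_s$ satisfy
\[
\dd a_s=A_s\,\dd W_s,\qquad \dd A_s=\sum_{k\in[d]}H_{s,k}\,\dd W_{s,k}-A_s^2\,\dd s .
\]
Here $H_{s,k}:=\E[Y_k\,YY^\top]$, where $Y:=X-a_s$ and $X\sim\pi_s$.
\end{fact}

\section{Gaussians Fitted to Convex Bodies}\label{sec:gauss}

Fix $\delta\in(0,1]$. For the rest of the paper, let
\begin{equation}\label{eq:params}
\Lambda:=\log\frac{4d}\delta,\qquad\sigma:=\frac1{C_1\Lambda},\qquad\Delta:=\frac1{C_2\Lambda^3},\qquad K:=\frac\Lambda\Delta=C_2\Lambda^4 ,
\end{equation}
where $C_1$ is a large universal constant and $C_2$ is a universal constant that is large in terms of $C_0$ and $C_1$. To a convex body $V$ we attach the distribution
\[
\gamma_V:=\Nor(\mu_V,\sigma^2\Sigma_V).
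\]
The map $V\mapsto\gamma_V$ commutes with invertible affine maps, so we may always take $V$ to be isotropic. In Section~\ref{ssec:inside} we show that $\gamma_V$ is concentrated inside $V$. In Section~\ref{ssec:stable} we show that it barely changes when a small part of $V$ is removed.

\subsection{Containment}\label{ssec:inside}

The next lemma is due to Bizeul and Klartag \cite{BK25}, and the method of proof goes back to Eldan and Lehec \cite{EL14}. We derive it from the facts above for completeness.

\begin{lemma}\label{lem:gauge}
If $V\subset\R^d$ is an isotropic convex body and $G\sim\Nor(0,I)$, then $\E\norm G_V=O(\log(2d))$.
\end{lemma}
\begin{proof}
Run the process of Fact~\ref{fact:sl}, and let $\tau$ be the first time that $\norm{A_s-I}_{\op}=\frac12$. Set $\beta:=16\log(2d)$ and $s_0:=\frac1{64\beta\psi^2}$. We first show that $\tau<s_0$ is unlikely.

Fix $s\le\tau$ and a unit vector $u$, and let $M:=\E[\ip uY\,YY^\top]$. The third moment tensor is symmetric, so $u^\top(\sum_kH_{s,k}^2)u=\norm M_\F^2$. Since $\ip uY$ has mean zero, Cauchy--Schwarz and \eqref{eq:quad} give
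\[
\norm M_\F^2=\E[\ip uY\,Y^\top MY]\le\norm{A_s}_{\op}^{1/2}\cdot2\psi\norm{A_s}_{\op}\norm M_\F .
\]
As $\norm{A_s}_{\op}\le\frac32$, we conclude that $\sum_kH_{s,k}^2\preceq16\psi^2I$.

Let $Q_s:=\sum_k\int_0^{s\wedge\tau}H_{s',k}\,\dd W_{s',k}$. The second derivative of $\tr\exp$ at $Q$ in direction $H$ is at most $\tr(e^QH^2)$. By It\^o's formula, $e^{-8\beta^2\psi^2s}\tr e^{\pm\beta Q_s}$ is therefore a nonnegative supermartingale for each choice of sign, with initial value $d$. The drift of $A_s$ up to time $s_0\wedge\tau$ has operator norm at most $\frac94s_0\le\frac14$. Hence $\tau\le s_0$ forces $\norm{Q_\tau}_{\op}\ge\frac14$, and optional stopping gives
\begin{equation}\label{eq:tau}
\Pr[\tau\le s_0]\le2d\exp\left(8\beta^2\psi^2s_0-\tfrac\beta4\right)=2de^{-\beta/8}=\frac1{2d}.
\end{equation}

Now let $Z_s:=a_{s\wedge\tau}+(W_s-W_{s\wedge\tau})$. We have $a_{s\wedge\tau}\in V$, so Fact~\ref{fact:inradius} and \eqref{eq:tau} give
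\[
\E\norm{Z_{s_0}}_V\le1+\sqrt{ds_0}\,\Pr[\tau\le s_0]\le2 .
\]
On the other hand, $Z_0=0$ and $\dd Z_s=D_s\,\dd W_s$, where $D_s$ is symmetric and $\frac12I\preceq D_s\preceq\frac32I$. Define $h(s,x):=\E\norm{x+\frac12\sqrt{s_0-s}\,G}_V$. This function is convex and $1$-Lipschitz in $x$, and for $s<s_0$ it is smooth and satisfies $\partial_sh+\frac18\tr\nabla^2h=0$. The drift of $h(s,Z_s)$ is thus $\frac12\tr((D_s^2-\frac14I)\nabla^2h)\ge0$. Letting $s\to s_0$,
\[
\tfrac12\sqrt{s_0}\;\E\norm G_V=h(0,0)\le\E\norm{Z_{s_0}}_V\le2 .
\]
Therefore $\E\norm G_V\le 4/\sqrt{s_0}=32\psi\sqrt\beta=O(\log(2d))$.
\end{proof}

\begin{corollary}\label{cor:inside}
For every convex body $V\subset\R^d$, we have $\gamma_V(V)\ge1-\frac\delta4$.
\end{corollary}
\begin{proof}
Take $V$ isotropic. By Lemma~\ref{lem:gauge} and Facts~\ref{fact:prob} and~\ref{fact:inradius}, except with probability $e^{-\Lambda}\le\frac\delta4$ we have $\norm G_V\le O(\log(2d))+\sqrt{2\Lambda}\le C_1\Lambda$. In that case $\sigma G\in V$.
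\end{proof}

\subsection{Stability}\label{ssec:stable}

We first bound the change in the moments. The important point is that the covariance bound is in Frobenius norm and has no polynomial factor in $d$.

\begin{lemma}\label{lem:moments}
Let $V'\subseteq V$ be convex bodies with $V$ isotropic and $\vol V\le e^\Delta\vol V'$. Then
\[
\norm{\mu_{V'}}\le2\sqrt\Delta\qquad\text{and}\qquad\norm{\Sigma_{V'}-I}_\F\le8\psi\sqrt\Delta .
\]
\end{lemma}
\begin{proof}
Let $X$ be uniform on $V$, and let $q:=\Pr[X\notin V']\le\Delta\le\frac12$. Conditioned on $X\in V'$, the point $X$ is uniform on $V'$. For any $g$ with $\E g(X)=0$, Cauchy--Schwarz gives
\[
\left|\E[g(X)\mid X\in V']\right|=\frac{\left|\E[g(X)\mathbb I_{X\notin V'}]\right|}{1-q}\le2\sqrt{\Delta\Var g(X)} .
\]
Taking $g(x)=\ip ux$ for unit vectors $u$ proves the first claim. Next take $g(x)=x^\top Mx-\tr M$, where $M$ is symmetric and $\norm M_\F=1$. By \eqref{eq:quad}, $\Var g(X)\le4\psi^2$. Maximizing over $M$ gives
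\[
\norm{\Sigma_{V'}+\mu_{V'}\mu_{V'}^\top-I}_\F\le4\psi\sqrt\Delta .
\]
The second claim follows because $\norm{\mu_{V'}}^2\le4\Delta\le4\psi\sqrt\Delta$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $V'\subseteq V$ be convex bodies with $\vol V\le e^\Delta\vol V'$. Then $\gamma_V(\calE)\le e\,\gamma_{V'}(\calE)+\delta$ for every event $\calE$.
\end{lemma}
\begin{proof}
Take $V$ isotropic and rescale both Gaussians by $\frac1\sigma$. They become $\Nor(0,I)$ and $\Nor(\nu,\Sigma)$, where $\nu:=\mu_{V'}/\sigma$ and $\Sigma:=\Sigma_{V'}$. By Lemma~\ref{lem:moments} and \eqref{eq:params}, we may choose $C_2$ large enough that
\[
\norm{\Sigma-I}_\F\le\frac1{16\Lambda}\qquad\text{and}\qquad\norm\nu\le\frac1{8\sqrt\Lambda}.
\]
Let $B:=\Sigma^{-1}-I$, so that $\norm B_\F\le\frac1{8\Lambda}$ and $\norm{\Sigma^{-1}}_{\op}\le2$. The logarithm of the density ratio at $z$ is
\[
\ell(z)=\tfrac12\left(z^\top Bz-\tr B\right)-\ip z{\Sigma^{-1}\nu}+\tfrac12\nu^\top\Sigma^{-1}\nu+\tfrac12\left(\tr B-\log\det(I+B)\right).
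\]
The last term is at most $\frac12\norm B_\F^2$, since $x-\log(1+x)\le x^2$ for $|x|\le\frac12$. Draw $z\sim\Nor(0,I)$ and apply Fact~\ref{fact:prob} to the first two terms. Except with probability $2e^{-\Lambda}\le\delta$,
\[
\ell(z)\le2\Lambda\norm B_\F+2\sqrt{2\Lambda}\norm\nu+\norm\nu^2+\tfrac12\norm B_\F^2\le\tfrac14+\tfrac{\sqrt2}4+\tfrac1{64}+\tfrac1{128}<1 .
\]
Splitting $\calE$ according to whether $\ell\le1$ gives the claim.
\end{proof}

\section{Private Selection via Volume Peeling}\label{sec:peel}

In this section we solve a more general problem than black-box estimation: privately finding a point in any convex set that grows with the data.

\begin{definition}[Monotone rule]\label{def:rule}
A \emph{monotone rule} assigns to each $\calD\in\calX^N$ and $S\subseteq[N]$ a compact convex set $V(S)\subset\R^d$, possibly empty. We require that $V(S)$ depends only on $S$ and $\calD_S$, and that $V(S)\subseteq V(S')$ whenever $S\subseteq S'$.
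\end{definition}

Given a public volume floor $v>0$, define the potential
\begin{equation}\label{eq:phi}
\Phi(S):=\begin{cases}1+\log\frac{\vol V(S)}v&\text{if }\vol V(S)\ge v,\\0&\text{otherwise.}\end{cases}
\end{equation}
This potential is nonnegative and nondecreasing in $S$. It jumps by at least $1$ when the volume crosses the floor.

\begin{algorithm}[h]
\caption{$\mathsf{VolumePeel}(\calD,V,v,\lambda,\delta)$}\label{alg:peel}
\textbf{Input:} Dataset $\calD\in\calX^N$, monotone rule $V$, floor $v>0$, rate $\lambda>0$, failure probability $\delta\in(0,1]$
\begin{algorithmic}[1]
\STATE Draw $S\subseteq[N]$ with probability proportional to $w(S):=\lambda^{|S|}\exp(-K\Phi(S))$
\IF{$\Phi(S)=0$}
\STATE \textbf{Return:} $\bot$
\ENDIF
\STATE \textbf{Return:} a sample from $\gamma_{V(S)}$
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:peel} releases only the final sample. The set $S$ and the parameters of the Gaussian stay hidden.

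\subsection{Privacy of Algorithm~\ref{alg:peel}}

Let $\gamma_S$ be the law of the output given $S$. The following lemma is the core of the argument. It says that adding an entry to $S$ either barely changes the output or is heavily penalized.

\begin{lemma}\label{lem:onestep}
For every $j\in[N]$, every $S\subseteq[N]\setminus\{j\}$, and every event $\calE$, writing $S^+:=S\cup\{j\}$,
\[
w(S^+)\le\lambda w(S)\qquad\text{and}\qquad w(S^+)\,\gamma_{S^+}(\calE)\le\lambda w(S)\left(e\,\gamma_S(\calE)+\delta\right).
\]
\end{lemma}
\begin{proof}
Let $\phi:=\Phi(S^+)-\Phi(S)\ge0$. Then $w(S^+)=\lambda w(S)e^{-K\phi}$, which gives the first claim.

If $\phi>\Delta$, then $e^{-K\phi}\le e^{-\Lambda}\le\delta$, and the second claim follows from $\gamma_{S^+}(\calE)\le1$. Suppose instead that $\phi\le\Delta<1$. By \eqref{eq:phi}, the two potentials are either both zero or both positive. If they are both zero, then $\gamma_{S^+}=\gamma_S$. If they are both positive, then $V(S)\subseteq V(S^+)$ are convex bodies whose volume ratio is at most $e^\Delta$, and Lemma~\ref{lem:close} applies.
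\end{proof}

\begin{lemma}\label{lem:privacy}
For every monotone rule, Algorithm~\ref{alg:peel} is $\left(\log((1+\lambda)(1+e\lambda)),\ \lambda\delta\right)$-DP.
\end{lemma}
\begin{proof}
Let $\calD,\calD'$ differ in entry $j$, and let $p,p'$ be the corresponding output distributions. All sums below range over $S\subseteq[N]\setminus\{j\}$. Define
\[
Z_0:=\sum_Sw(S),\qquad p_0(\calE):=\frac1{Z_0}\sum_Sw(S)\gamma_S(\calE).
\]
By Definition~\ref{def:rule}, $p_0$ is the same for $\calD$ and $\calD'$. On input $\calD$, the normalizing constant is $Z:=\sum_S(w(S)+w(S^+))$, and
\[
p(\calE)=\frac1Z\sum_S\left(w(S)\gamma_S(\calE)+w(S^+)\gamma_{S^+}(\calE)\right).
\]
Lemma~\ref{lem:onestep} gives $Z_0\le Z\le(1+\lambda)Z_0$. Dropping the terms with $S^+$ gives a lower bound on $p(\calE)$, and applying Lemma~\ref{lem:onestep} to them gives an upper bound:
\[
\frac{p_0(\calE)}{1+\lambda}\le p(\calE)\le(1+e\lambda)\,p_0(\calE)+\lambda\delta .
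\]
The same bounds hold for $p'$. Hence $p(\calE)\le(1+e\lambda)(1+\lambda)\,p'(\calE)+\lambda\delta$.
\end{proof}

\subsection{Utility of Algorithm~\ref{alg:peel}}

It remains to check that the penalty does not make $S$ too small.

\begin{lemma}\label{lem:size}
Suppose that $\vol V([N])\le e^Lv$ for some $L\ge0$. Then for every $t$, the set drawn by Algorithm~\ref{alg:peel} satisfies
\[
\Pr[|S|<t]\le e^{K(L+1)}\Pr\left[\Bin\left(N,\tfrac\lambda{1+\lambda}\right)<t\right].
\]
\end{lemma}
\begin{proof}
We have $0\le\Phi(S)\le L+1$ for all $S$. So $w(S)\le\lambda^{|S|}$, and the sum of all weights is at least $(1+\lambda)^Ne^{-K(L+1)}$. Thus each $S$ has probability at most $e^{K(L+1)}\lambda^{|S|}(1+\lambda)^{-N}$. Now sum over $|S|<t$.
\end{proof}

\begin{theorem}\label{thm:monotone}
Let $\eps,\delta\in(0,1]$ and $\lambda:=\frac\eps4$. For every monotone rule and every $v>0$, Algorithm~\ref{alg:peel} is $(\eps,\delta)$-DP. Suppose that on input $\calD$ we have $\vol V(S)\ge v$ whenever $|S|\ge t$, that $\vol V([N])\le e^Lv$, and that
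\begin{equation}\label{eq:N}
N\ge\frac{40}\eps\left(t+K(L+2)\right),\qquad\text{where } K=O\left(\log^4\tfrac{4d}\delta\right).
\end{equation}
Then the output lies in $V([N])$ with probability at least $1-\frac\delta2$.
\end{theorem}
\begin{proof}
Privacy follows from Lemma~\ref{lem:privacy}, since $(1+\lambda)(1+e\lambda)\le e^{(1+e)\lambda}\le e^\eps$ and $\lambda\le1$.

We have $\frac\lambda{1+\lambda}\ge\frac\eps5$, so the binomial in Lemma~\ref{lem:size} has mean at least $8t+8K(L+2)$. By Fact~\ref{fact:prob},
\[
\Pr[|S|<t]\le e^{K(L+1)}e^{-K(L+2)}=e^{-K}\le\tfrac\delta4 .
\]
If $|S|\ge t$, then $\Phi(S)>0$. By Corollary~\ref{cor:inside}, the output then lies in $V(S)\subseteq V([N])$ except with probability $\frac\delta4$.
\end{proof}

\begin{remark}\label{rem:few}
A larger rate keeps almost all of the data. For $1\le k<N$, run Algorithm~\ref{alg:peel} with $\lambda=\frac{2N}k$ and with $\frac\delta\lambda$ in place of $\delta$, which also changes $K$. By Lemma~\ref{lem:privacy}, it is $(2\log\frac Nk+3,\delta)$-DP. In the binomial of Lemma~\ref{lem:size}, each entry is omitted with probability at most $\frac k{2N}$, so $\Pr[|S|<N-k]\le e^{K(L+1)-k/6}$. Hence the utility guarantee of Theorem~\ref{thm:monotone} holds with $t=N-k$, with \eqref{eq:N} replaced by $k\ge6K(L+2)$.
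\end{remark}

\section{Black-Box Estimation}\label{sec:blackbox}

\subsection{The reduction}

We now apply Theorem~\ref{thm:monotone} to the effective hull \eqref{eq:hull}. The function $f$ may also depend on the index set $T$.

\begin{theorem}\label{thm:hull}
Let $\eps,\delta\in(0,1]$, $r>0$, and $t\in[N]$, and let $f$ be any function with values in $\R^d$. There is an $(\eps,\delta)$-DP algorithm that evaluates $f$ only on the sets $\calD_T$ with $|T|=t$ and has the following guarantee. If $\calH_t(\calD)$ has diameter at most $\rho$, and \eqref{eq:N} holds with $L:=d\log(1+\frac\rho r)$, then with probability at least $1-\frac\delta2$ the output is within distance $r$ of $\calH_t(\calD)$.
\end{theorem}
\begin{proof}
Let $V(S):=\emptyset$ if $|S|<t$, and otherwise let
\[
V(S):=\conv\{f(\calD_T):T\subseteq S,\ |T|=t\}+\ball(r).
\]
This is a monotone rule. Take $v:=\vol\ball(r)$. Then $\vol V(S)\ge v$ whenever $|S|\ge t$. Moreover, $V([N])=\calH_t(\calD)+\ball(r)$ lies in a ball of radius $\rho+r$, so its volume is at most $e^Lv$. Now apply Theorem~\ref{thm:monotone}.
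\end{proof}

\begin{remark}\label{rem:grid}
If $f$ takes values in $\{0,\ldots,X\}^d$, the output can be placed exactly in $\calH_t(\calD)$, with $L=d+d\log(dX)$. Omit the ball from $V(S)$. For a nonempty lattice polytope of dimension $k$, let $\mathrm{nvol}$ be $k!$ times its $k$-dimensional volume, measured relative to the integer lattice in its affine hull. This is a positive integer. Coning over a lattice point outside the affine hull multiplies it by a positive integer, so $\mathrm{nvol}$ is monotone under inclusion, and it is at most $d!\,X^d$. Set $\Phi(S):=1+\dim V(S)+\log\mathrm{nvol}\,V(S)$ when $V(S)\ne\emptyset$, and $\Phi(S):=0$ otherwise. Then $\Phi$ is monotone, is at most $L+1$, and jumps by at least $1$ when the dimension grows. The proofs in Section~\ref{sec:peel} go through, with $\gamma_V$ defined inside the affine hull of $V$.
\end{remark}

Our main statistical result follows by a union bound.

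\begin{theorem}\label{thm:stat}
Let $\eps,\delta\in(0,1]$ and $\rho,r>0$, and let $f$ be a possibly randomized estimator that maps $m$ samples to $\R^d$. For any integer $t\ge1$, put
\[
L:=d\log\left(1+\tfrac\rho r\right),\qquad N:=\left\lceil\tfrac{40}\eps\left(t+K(L+2)\right)\right\rceil,\qquad\Gamma:=t\log\tfrac{eN}t+\log\tfrac2\delta .
\]
There is an $(\eps,\delta)$-DP algorithm that takes $n:=N\lceil\frac mt\rceil$ samples and has the following guarantee. Let $P$ be any distribution, and let $\calC\subset\R^d$ be any convex set of diameter at most $\rho$ such that $f$, run on $m$ i.i.d.\ samples from $P$, lands in $\calC$ with probability at least $1-e^{-\Gamma}$. Then on $n$ i.i.d.\ samples from $P$, the algorithm lands within distance $r$ of $\calC$ with probability at least $1-\delta$.

In particular, the choice $t=\lceil K(L+2)\rceil$ gives
\begin{equation}\label{eq:main}
\Gamma=O\left(d\,\log\left(2+\tfrac\rho r\right)\log^4\left(\tfrac{4d}\delta\right)\log\tfrac2\eps\right)\qquad\text{and}\qquad n=O\left(\frac{m+\Gamma}\eps\right).
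\end{equation}
\end{theorem}
\begin{proof}
Split the samples into $N$ blocks of size $\lceil\frac mt\rceil$. For each $T\subseteq[N]$ with $|T|=t$, let $f(\calD_T)$ be the result of running $f$ on the first $m$ samples in these blocks, with random coins drawn in advance for $T$. Run the algorithm of Theorem~\ref{thm:hull}. For every fixing of the coins it is $(\eps,\delta)$-DP with respect to changing a block, and hence with respect to changing a sample.

Each evaluation uses $m$ i.i.d.\ samples from $P$, and there are $\binom Nt\le(\frac{eN}t)^t$ evaluations. So all of them lie in $\calC$ except with probability $\frac\delta2$. In that case $\calH_t(\calD)\subseteq\calC$ by convexity, and Theorem~\ref{thm:hull} gives the claim. For the stated choice of $t$, we have $N=O(\frac t\eps)$ and $t\le\Gamma$, which gives \eqref{eq:main}.
\end{proof}

\subsection{Examples}

\paragraph{Convex risk minimization.} Taking $\calC$ as in \eqref{eq:sets} and $r=\frac\alpha G$ gives the following.

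\begin{corollary}\label{cor:risk}
Let the population risk $F_P$ be convex and $G$-Lipschitz, and suppose its set of $\alpha$-minimizers has diameter at most $\rho$. Suppose some learner has excess risk at most $\alpha$ from $m$ samples with probability $1-e^{-\Gamma}$, where $\Gamma$ is as in \eqref{eq:main} with $r=\frac\alpha G$. Then an $(\eps,\delta)$-DP learner has excess risk at most $2\alpha$ from $O(\frac{m+\Gamma}\eps)$ samples, with probability $1-\delta$.
\end{corollary}

The product $G\rho$, which multiplies the error in the standard bounds for private convex optimization, appears here only inside a logarithm. Any fast rate or adaptivity of the non-private learner is inherited.

As an illustration, consider logistic regression with covariates $X\sim\Nor(0,\Sigma)$, where $\Sigma$ is unknown and $I\preceq\Sigma\preceq\kappa I$. Let the labels follow the logistic model with parameter $\theta_\star$, where $\norm{\Sigma^{1/2}\theta_\star}\le B$ and $B\ge e$. Chardon, Lerasle, and Mourtada \cite{CLM24} show that, for a universal constant $C$, if $m\ge CB(d+s)$ then the maximum likelihood estimator has excess risk at most $\frac{C(d+s)}m$ with probability $1-Ce^{-s}$. The risk is convex and $\sqrt{\kappa d}$-Lipschitz. To bound $\rho$, note that with probability at least $\frac1{4B}$ we have both $|\ip{\theta_\star}X|\le1$ and $|\ip\theta X|\ge\frac{\norm\theta}{4B}$. On that event each label has conditional probability at least $\frac14$, so $F_P(\theta)\ge\frac{\norm\theta}{64B^2}$. Since $F_P(0)=\log2$, this gives $\rho=O(B^2)$ for $\alpha\le1$. Corollary~\ref{cor:risk} now yields a private learner that uses $\frac d\eps(B+\frac1\alpha)$ samples, up to polylogarithmic factors in $d,\kappa,B,\frac1\alpha,\frac1\eps,\frac1\delta$.

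\paragraph{The geometric median in every norm at once.} Let $\calD$ consist of $n$ points in $\R^d$ with diameter at most $\rho$, and assume $n\ge\frac{80}\eps K(L+2)$. Apply Theorem~\ref{thm:hull} with one point per block, $f$ equal to the mean, and $t=\lfloor\frac{\eps n}{80}\rfloor$. For an arbitrary norm $\norm\cdot_*$, let $c(z):=\frac1n\sum_i\norm{x_i-z}_*$. The mean of any $t$ points is within $\frac nt\,c(z)$ of $z$, for every $z$. By convexity and the triangle inequality, every $y\in\calH_t(\calD)$ satisfies $c(y)\le(1+\frac{160}\eps)\min_zc(z)$. For constant $\eps$, one private point is thus within Euclidean distance $r$ of a constant-factor geometric median for all norms simultaneously.

\section{Lower Bound}\label{sec:lower}

Theorem~\ref{thm:stat} multiplies the sample size by $\frac dt\cdot\frac1\eps$ for $t\le\min(d,m)$, and it requires $\Gamma\approx t$, both up to logarithms. We now show that this cannot be improved, even by an algorithm that is tailored to the problem.

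\begin{theorem}\label{thm:lower}
Let $d\ge32$, $\Gamma>0$, $m\ge8\Gamma$, $\eps\in(0,1]$, and $\delta\le\frac\eps{10d}$. There is a family of distributions $P$, each with a convex set $\calC_P\subseteq\ball(1)$, such that the following hold.
\begin{enumerate}
\item Some estimator lands in $\calC_P$ from $m$ samples with probability at least $1-e^{-\Gamma}$, for every $P$.
\item Any $(\eps,\delta)$-DP algorithm that lands within distance $\frac1{20\sqrt d}$ of $\calC_P$ with probability $0.9$, for every $P$, needs more than $\frac d{32\,\Gamma\eps}\cdot m$ samples.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\eta:=\frac{4\Gamma}m\le\frac12$. For $A\subseteq[d]$, let $P_A$ put mass $\frac\eta d$ on the basis vector $e_j$ for each $j\in A$, and the remaining mass on $0$. Let $\calC_A:=\conv\{e_j:j\in A\}$. The family consists of the $P_A$ with $|A|\ge\frac d4$. The estimator that returns the first nonzero sample fails with probability at most $(1-\frac\eta4)^m\le e^{-\Gamma}$. This proves the first claim.

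For the second, suppose an algorithm succeeds with $n\le\frac{dm}{32\Gamma\eps}=\frac d{8\eta\eps}$ samples. Convert its output $y$ into an index $J$, drawn with probability proportional to $|y_J|$, or uniformly if $y=0$. When the algorithm succeeds, $y$ is within $\frac1{20}$ of $\calC_A$ in $\ell_1$, so $J\notin A$ with probability at most $\frac1{19}$. Now draw $A$ uniformly from all subsets of $[d]$. By Hoeffding's inequality, $\Pr[|A|<\frac d4]\le e^{-d/8}<0.02$. Therefore
\begin{equation}\label{eq:miss}
\Pr[J\notin A]\le0.02+0.1+\tfrac1{19}<0.18 .
\end{equation}

Fix $A$ and $j\notin A$. A sample from $P_{A\cup\{j\}}^{\otimes n}$ is obtained from a sample from $P_A^{\otimes n}$ by changing each zero to $e_j$ independently, with a probability that is at most $\frac{2\eta}d$. Given the original sample, the number $h$ of changes is dominated by $\Bin(n,\frac{2\eta}d)$, whose mean is at most $\frac1{4\eps}$. Using $e^\eps-1\le2\eps$, we get
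\[
\E e^{\eps h}\le e^{1/2}\le2\qquad\text{and}\qquad\E[he^{\eps h}]\le\frac{e^{3/2}}{4\eps}\le\frac2\eps .
\]
Group privacy \eqref{eq:group} then gives $\Pr_{A\cup\{j\}}[J=j]\le2\Pr_A[J=j]+\frac{2\delta}\eps$. Sum this over $j\notin A$ and average over $A$. By \eqref{eq:miss},
\[
\Pr[J\in A]\le2\Pr[J\notin A]+\frac{d\delta}\eps<0.46 .
\]
Together with \eqref{eq:miss}, this contradicts $\Pr[J\in A]+\Pr[J\notin A]=1$.
\end{proof}

\begin{remark}\label{rem:nonconvex}
Convexity is essential in Theorem~\ref{thm:stat}. In the proof above, replace the $d$ basis vectors by $M$ vertices of $\{\pm1\}^d$, where $32\le M\le\min(2^d,\frac\eps{10\delta})$. Let $\calC_A$ be the finite set of vertices indexed by $A$, let $J$ index the vertex nearest to the output, and take $\eta=\frac12$. Then $8\Gamma$ samples give confidence $1-e^{-\Gamma}$ without privacy, while a private algorithm needs more than $\frac M{4\eps}$ samples to land within distance $\frac12$ of $\calC_A$.
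\end{remark}

\end{document}
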